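\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\vr}{\varrho}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ov}[1]{\overline{#1}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\dt}{\,{\rm d}t}
\newcommand{\dm}{\,{\rm d}\mathfrak{m}}
\newcommand{\bProof}{\noindent{\bf Proof: }}
\newcommand{\eProof}{\par\rightline{Q.E.D.}\medskip}

\title{On bounded entropy solutions to the 1D Euler system of gas dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider the Euler system describing the motion of a polytropic gas in one space dimension. By means of convex integration we show that any Riemann problem whose standard solution contains a shock, no matter how weak, has infinitely many bounded entropy solutions, and that the same occurs for certain Lipschitz initial data. This applies both to the complete system and to the isentropic one with the local energy inequality. The result extends to weak shocks of genuinely nonlinear systems with a convex entropy under an explicit rank condition. In particular, entropy solutions of compressible potential flow are not unique, contrary to a conjecture of Elling.
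\end{abstract}

\section{Introduction}
\label{i}

The motion of an inviscid gas in a straight tube is the model example in the theory of hyperbolic conservation laws. The density $\vr=\vr(t,x)$, the velocity $u=u(t,x)$, the pressure $p$, and the internal energy per unit volume $e$ obey the \emph{Euler system}:
\begin{align}
\partial_t \vr + \partial_x(\vr u) &= 0, \label{i1}\\
\partial_t(\vr u) + \partial_x(\vr u^2 + p) &= 0, \label{i2}\\
\partial_t E + \partial_x\big((E+p)u\big) &= 0, \qquad E = \tfrac12 \vr u^2 + e, \label{i3}
\end{align}
where $x\in\R$. We suppose the gas is polytropic, meaning $e=p/(\gamma-1)$ with $\gamma>1$. In the \emph{complete} system, equations (\ref{i1}--\ref{i3}) are accompanied by the Second law of thermodynamics,
\begin{equation}\label{i4}
\partial_t\big(\vr\chi(S)\big) + \partial_x\big(\vr u\chi(S)\big) \ge 0, \qquad S=\log(p/\vr^\gamma),
\end{equation}
required for every continuous non-decreasing function $\chi$. In the \emph{isentropic} system, we have $p=\vr^\gamma$, and the role of (\ref{i4}) is played by the local energy inequality, that is, by (\ref{i3}) with ``$\le$'' in place of ``$=$''.

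Both systems can be written as
\begin{equation}\label{i5}
\partial_t U + \partial_x F(U) = 0, \qquad \partial_t\eta(U) + \partial_x q(U) \le 0, \qquad U(0,\cdot)=U_0,
\end{equation}
where $U$ ranges in an open set $\mathcal O\subset\R^n$ and $Dq=D\eta\,DF$. We call $U$ a \emph{bounded entropy solution} if it is measurable, takes values in a compact subset of $\mathcal O$, and
\begin{equation}\label{i6}
\int_0^\infty\!\!\int_\R \big(U\partial_t\varphi + F(U)\partial_x\varphi\big)\dx\dt = -\int_\R U_0\varphi(0,\cdot)\dx,
\end{equation}
\begin{equation}\label{i7}
\int_0^\infty\!\!\int_\R \big(\eta(U)\partial_t\varphi + q(U)\partial_x\varphi\big)\dx\dt \ge -\int_\R \eta(U_0)\varphi(0,\cdot)\dx
\end{equation}
for any $\varphi\in C^\infty_c(\R^2)$, $\varphi\ge0$. For the Euler system, $\mathcal O$ consists of the states with positive density and pressure. We take $\eta=E$ in the isentropic case, while in the complete case (\ref{i7}) is imposed for all $\eta=-\vr\chi(S)$ at once.

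In one space dimension, the entropy inequality is known to single out a solution under various extra hypotheses. This is so as long as a Lipschitz solution exists, see Dafermos \cite{Daf} and DiPerna \cite{DiP1}, and in the class of solutions of small total variation, see Bressan and De Lellis \cite{BrDL}. For $2\times2$ systems with small BV data, Chen, Krupa and Vasseur \cite{CKV} proved uniqueness among bounded solutions that have strong traces on Lipschitz curves. For a scalar equation with uniformly convex flux, one uniformly convex entropy suffices with no further hypothesis, see Panov \cite{Pan} and De Lellis et al. \cite{DOW}.

In higher dimensions uniqueness fails. This was discovered by De Lellis and Sz\'ekelyhidi \cite{DLS} and extended to Riemann and Lipschitz data by Chiodaroli et al. \cite{CDK}, see also \cite{KKMM,MaKl} and the recent papers \cite{BoMa,Hor}. These constructions rest on oscillations of the solenoidal part of the momentum, which are not available on the line.

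To the best of our knowledge, it has remained open whether a strictly hyperbolic system with a strictly convex entropy in one dimension can have two bounded entropy solutions with the same data. The problem is stated in the survey by Bressan \cite{Bre}. A related question, going back to DiPerna \cite{DiP2} and formulated by Kirchheim, M\"uller and \v Sver\'ak \cite{KMS}, is whether one entropy is enough to exclude persistent oscillations in the $p$-system. Convex integration of such problems usually starts from a so-called $T_N$ configuration, but the $p$-system with its energy contains neither $T_4$ nor $T_5$, see Lorent and Peng \cite{LoPe}, Johansson and Tione \cite{JoTi}, and also \cite{KrSz}. Chen, Vasseur and Yu \cite{CVY} obtained non-unique continuous solutions for a class of one-dimensional systems, without an entropy inequality. Finally, Elling \cite{Ell} conjectured that entropy solutions of compressible \emph{potential} flow are unique.

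We show that the one-dimensional Euler system is \emph{not well posed} in the class of bounded entropy solutions. In Section \ref{I} we construct, for a general system satisfying a rank condition, infinitely many solutions that stay close to a constant state and conserve the entropy exactly. In Section \ref{s} these solutions are placed behind a shock. This yields infinitely many bounded entropy solutions of the complete and of the isentropic system for any $\gamma>1$ and \emph{any} Riemann data producing a shock. We also obtain a similar result for general systems, which disproves Elling's conjecture. The question of compactness is settled in Section \ref{c}.

One step of our construction resembles a device used by Feireisl, Gwiazda and \'Swierczewska-Gwiazda \cite{FGS} for the Savage-Hutter model. If the energy of the oscillating unknown is chosen in advance, a nonlinear term in the equations becomes linear and can be absorbed in the definition of subsolutions. We work with the amplitude $\tau$ of a sound wave. Prescribing the relation $\tau^2=\mu\tau+\nu$ turns the fluxes into affine functions of $\tau$. Their constant part is controlled by the energy $\nu$ and the asymmetry $\mu$, and their linear part is absorbed by the choice of the wave direction. Such a wave takes two values, and so it dissipates energy at one half of its fronts and creates it at the other half. The balance is restored by much finer waves of \emph{another} characteristic family, which carry the energy between the fronts. These are corrected in the same way, and so on. No $T_N$ configuration is used.

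Several standard tools are employed as well. The reduction of the error in stages is due to Nash \cite{Nash}, the sets we construct form an in-approximation in the sense of Gromov \cite{Gro} and M\"uller and \v Sver\'ak \cite{MuSv}, and the Baire category argument follows \cite{DLS}. Fan subsolutions and the use of a compression wave come from \cite{CDK}, and their combination with auxiliary classical waves from \cite{MaKl}.

\section{Infinitely many entropy conserving solutions}
\label{I}

The construction proceeds as follows. We regard the $n$ conservation laws and the entropy \emph{equality} as a linear system with a pointwise constraint. We show that a state violating the constraint in a suitable way lies between two states violating it less. Iterating this step we get an open set of subsolutions, to which Baire's theorem applies.

Let $n\ge2$ and let $F,\eta,q$ be smooth in $\mathcal O$, with
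\begin{equation}\label{I1}
DF\,r_j=\lambda_jr_j,\quad \lambda_1<\dots<\lambda_n,\qquad Dq=D\eta\,DF,\qquad D^2\eta>0,
\end{equation}
where $r_j=r_j(U)$ are smooth non-vanishing fields. We collect the densities and the fluxes in
\[
Z(U)=\big[(U,\eta(U)),\,(F(U),q(U))\big]\in\R^{n+1}\times\R^{n+1}.
\]
A flux may coincide with the next density, as the mass flux does with the momentum. To allow for this, we fix a possibly empty set $L\subset\{1,\dots,n\}$ such that $Z$ takes values in
\[
V=\left\{z=[A,B]\in\R^{n+1}\times\R^{n+1}\ \Big|\ B_l=A_{l+1}\ \mbox{for}\ l\in L\right\}.
\]
We write $U[z]=(A_1,\dots,A_n)$ and $W=\{z\in V\ |\ U[z]=0\}$. The vectors
\begin{equation}\label{I2}
X_j=\frac12D^2Z[r_j,r_j],\qquad Y_j=\frac16D^3Z[r_j,r_j,r_j]+\frac12D^2Z[r_j,(Dr_j)r_j]
\end{equation}
belong to $W$. We say that the \emph{rank condition} holds at $U_*\in\mathcal O$ if there is a possibly empty set $J\subset\{1,\dots,n\}$ such that
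\begin{equation}\label{I3}
X_1(U_*),\dots,X_n(U_*)\ \mbox{and}\ Y_j(U_*),\ j\in J,\ \mbox{form a basis of}\ W.
\end{equation}
Multiplying the fields $r_j$ by non-zero constants does not affect (\ref{I3}).

Our aim in this section is the following result.

\begin{Theorem}\label{TI}
Let (\ref{I1}) and (\ref{I3}) hold, and let $\delta>0$. Then there are $\kappa>0$ and $\ep_0>0$ with the following property. Let $\Omega\subset\R^2$ be a non-empty open set, and let
\begin{equation}\label{I4}
\Ov z=Z(\Ov U)+\ep\sum_{j=1}^nX_j(\Ov U),\qquad |\Ov U-U_*|<\kappa,\quad 0<\ep<\ep_0.
\end{equation}

Then there is a sequence of measurable functions $U_m:\Omega\to\mathcal O$, $|U_m-U_*|\le\delta$, such that $[A,B]=1_\Omega\,(Z(U_m)-\Ov z)$ satisfies
\begin{equation}\label{I5}
\partial_tA+\partial_xB=0\quad\mbox{in}\ \mathcal D'(\R^2)
\end{equation}
for any $m$, and $Z(U_m)\to\Ov z$ weakly-$*$ in $L^\infty(\Omega;V)$.
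\end{Theorem}

\begin{Remark}\label{RI}
As $\Ov z\notin Z(\mathcal O)$, the restrictions of the functions $U_m$ to any non-empty open subset of $\Omega$ form an infinite set.
\end{Remark}

The proof of Theorem \ref{TI} occupies the rest of the section. We fix $\kappa\le\delta/3$ so that the closed ball $\mathcal N$ of radius $3\kappa$ around $U_*$ lies in $\mathcal O$ and (\ref{I3}) holds, with the same $J$, at each of its points. We set $K=Z(\mathcal N)$.

\subsection{Convex integration ansatz}

We look for $z:\Omega\to K$ such that $1_\Omega(z-\Ov z)$ solves (\ref{I5}). For $z\in V$ with $U=U[z]\in\mathcal N$, the failure of the constraint is measured by the \emph{defect}
\[
w[z]=z-Z(U)=\sum_{j=1}^n\alpha_j[z]X_j(U)+\sum_{j\in J}\beta_j[z]Y_j(U)\in W.
\]
Thus $\alpha[z]=\mathbb A(U)w[z]$ and $\beta[z]=\mathbb B(U)w[z]$, where the linear maps $\mathbb A(U):W\to\R^n$ and $\mathbb B(U):W\to\R^J$ depend smoothly on $U$.

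The plane waves of (\ref{I5}) with speed $s$ have amplitudes in
\[
\Lambda_s=\{z\in V\ |\ \mathcal R_sz=0\},\qquad\mbox{where}\ \mathcal R_s[A,B]=B-sA.
\]
We put $\Lambda=\bigcup_{s\in\R}\Lambda_s$. To parametrize this cone, split $\{1,\dots,n+1\}$ into \emph{blocks} of consecutive indices, with $l$ and $l+1$ in the same block if and only if $l\in L$. Then $[A,sA]\in V$ exactly when the entries of $A$ in each block have the form $c,cs,cs^2,\dots$. Consequently, $\Lambda$ is the range of a polynomial map $\mathcal P(\pi)$, where $\pi$ consists of the speed $s$ and one number $c$ for each block.

By (\ref{I1}), we have
\begin{equation}\label{I6}
\mathcal R_s\big(DZ\,r_j\big)=(\lambda_j-s)\,(r_j,D\eta\,r_j).
\end{equation}
In particular $DZ\,r_j\in\Lambda_{\lambda_j}$, so that
\[
DZ(U)r_j(U)=\mathcal P(\pi_j(U))
\]
for a smooth function $\pi_j$ whose speed component is $\lambda_j$.

\subsection{Entropy flux of the oscillations}

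For $y\in\R^{n+1}$, set $\ell_U(y)=y_{n+1}-D\eta(U)(y_1,\dots,y_n)$. The $n$ vectors $(r_j,D\eta\,r_j)$ form a basis of the kernel of $\ell_U$. Differentiating $Dq=D\eta\,DF$ we get
\[
D^2q[r_j,r_j]=\lambda_jD^2\eta[r_j,r_j]+D\eta\,D^2F[r_j,r_j],
\]
and therefore
\begin{equation}\label{I7}
\ell_U(\mathcal R_sX_j)=\frac12(\lambda_j-s)D^2\eta[r_j,r_j].
\end{equation}
This says that small oscillations of the $j$-th family transport entropy with the speed $\lambda_j$. The next lemma is the only point in the proof where $n\ge2$ is needed.

\begin{Lemma}\label{L1}
Let $U\in\mathcal N$ and $1\le i\le n$. Define a linear map $\mathcal L_{i,U}$ with values in $W$ by
\[
\mathcal L_{i,U}\,\xi=\zeta'-DZ(U)U[\zeta'],\qquad \zeta'=D\mathcal P(\pi_i(U))\xi.
\]
Then $\mathbb B(U)\mathcal L_{i,U}$ maps onto $\R^J$, and it has a right inverse bounded uniformly for $U\in\mathcal N$.
\end{Lemma}

\bProof
Let $V'\subset V$ be the sum of the range of $D\mathcal P(\pi_i(U))$, the range of $DZ(U)$, and the span of $X_1,\dots,X_n$. We claim that $V'=V$.

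Varying the parameters $c$ we see that $V'$ contains $\Lambda_{\lambda_i}$, the kernel of $\mathcal R_{\lambda_i}$ in $V$. It is therefore enough to show $\mathcal R_{\lambda_i}V'=\R^{n+1}$. Differentiating the identity $\mathcal R_s\mathcal P=0$ with respect to $s$ gives
\[
\mathcal R_{\lambda_i}\partial_s\mathcal P(\pi_i(U))=(r_i,D\eta\,r_i).
\]
Together with (\ref{I6}) for $j\ne i$, this shows that $\mathcal R_{\lambda_i}V'$ contains the kernel of $\ell_U$. By (\ref{I7}), the vector $\mathcal R_{\lambda_i}X_j$ lies outside this kernel for $j\ne i$. The claim follows.

Given $\beta\in\R^J$, we may thus write
\[
\sum_{j\in J}\beta_jY_j=\zeta'+DZ(U)y+\sum_{j=1}^n\alpha_jX_j,\qquad \zeta'=D\mathcal P(\pi_i(U))\xi.
\]
Applying $U[\,\cdot\,]$ we find $y=-U[\zeta']$, whence $\mathbb B(U)\mathcal L_{i,U}\xi=\beta$. The uniform bound follows by continuity and compactness.
\eProof

\subsection{Determining the wave direction}

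The following splitting is the core of the construction.

\begin{Lemma}\label{L2}
For any $M\ge1$ there are $C\ge1$ and $a_*\in(0,1)$ with the following property. Suppose that $0<a<a_*$, $1\le i\le n$, and
\[
|U[z]-U_*|\le2\kappa,\qquad |w[z]|\le Ma^2,\qquad 0<\nu\le Ma^2,\qquad |\mu|\le Ma,
\]
where $\mu=0$ if $i\notin J$.

Then $z$ lies on a segment $[z_-,z_+]$ such that $z_+-z_-\in\Lambda$, $|U[z_\pm]-U[z]|\le Ca$, and
\begin{align}
\big|\alpha_j[z_\pm]-\alpha_j[z]+\nu\,1_{j=i}\big|&\le Ca^3,\qquad j=1,\dots,n,\label{I8}\\
\big|\beta_j[z_\pm]-\beta_j[z]+\mu\nu\,1_{j=i}\big|&\le Ca^4,\qquad j\in J.\label{I9}
\end{align}
\end{Lemma}

\bProof
Functions with no argument shown are evaluated at $U=U[z]$. The constants in $O(\cdot)$ depend only on $M$ and on the system restricted to $\mathcal N$. We take $a_*$ so small that all states appearing below belong to $\mathcal N$.

Let $\tau_-<0<\tau_+$ be the roots of $\tau^2=\mu\tau+\nu$. For $\tau=\tau_\pm$ we have $\tau=O(a)$ and
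\begin{equation}\label{I10}
\tau^2=\mu\tau+\nu,\qquad \tau^3=(\mu^2+\nu)\tau+\mu\nu.
\end{equation}
We set
\[
z_\pm=z+\tau_\pm\zeta,\qquad \zeta=\mathcal P\big(\pi_i(\widehat U)+\xi\big)\in\Lambda,\qquad \widehat U=U+\frac\mu2r_i,
\]
where $\xi=O(a^2)$ will be fixed at the end. Denoting $r=U[\zeta]$, we have $U[z_\pm]=U+\tau_\pm r$ and
\begin{equation}\label{I11}
r=r_i(\widehat U)+O(a^2)=r_i+\frac\mu2(Dr_i)r_i+O(a^2).
\end{equation}

Taylor's formula combined with (\ref{I10}) yields
\begin{align*}
w[z_\pm]&=w[z]+\tau_\pm\zeta-\big(Z(U+\tau_\pm r)-Z(U)\big)\\
&=w[z]-\nu\Big(\frac12D^2Z[r,r]+\frac\mu6D^3Z[r,r,r]\Big)+\tau_\pm\Theta(\xi)+O(a^4),
\end{align*}
where
\[
\Theta(\xi)=\zeta-DZ\,r-\frac\mu2D^2Z[r,r]-\frac{\mu^2+\nu}6D^3Z[r,r,r]\in W
\]
is the same for both signs. By (\ref{I11}) and (\ref{I2}), the expression multiplied by $\nu$ equals $X_i+\mu Y_i+O(a^2)$. Hence
\begin{equation}\label{I12}
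w[z_\pm]=\Ov w+\tau_\pm\Theta(\xi)+O(a^4),\qquad \Ov w=w[z]-\nu X_i-\mu\nu Y_i=O(a^2).
\end{equation}

For $\xi=0$ we have $r=r_i(\widehat U)$ and
\[
\zeta=DZ(\widehat U)r=DZ\,r+\frac\mu2D^2Z[r,r]+O(a^2).
\]
Moreover, the derivative of $\Theta$ with respect to $\xi$ is $\mathcal L_{i,U}+O(a)$. Consequently,
\begin{equation}\label{I13}
\Theta(0)=O(a^2),\qquad \Theta(\xi)=\Theta(0)+\mathcal L_{i,U}\xi+O(a^3).
\end{equation}

Applying $\mathbb A(U+\tau_\pm r)=\mathbb A+O(a)$ to (\ref{I12}), we obtain $\alpha[z_\pm]=\mathbb A\Ov w+O(a^3)$, which is (\ref{I8}). Applying $\mathbb B(U+\tau_\pm r)=\mathbb B+\tau_\pm D\mathbb B[r_i]+O(a^2)$, we obtain
\[
\beta[z_\pm]=\mathbb B\Ov w+\tau_\pm\Big(D\mathbb B[r_i]\Ov w+\mathbb B\Theta(0)+\mathbb B\mathcal L_{i,U}\xi\Big)+O(a^4).
\]
The first two terms in the bracket are independent of $\xi$ and of size $O(a^2)$. By Lemma \ref{L1}, there is $\xi=O(a^2)$ for which the bracket vanishes, and (\ref{I9}) follows. If $J$ is empty, we simply take $\xi=0$.
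\eProof

\subsection{Construction of solutions by convex integration}

\subsubsection{Subsolutions}

Put $a_k=2^{-k}\sqrt\ep$. For $k=0,1,\dots$, let $\mathcal V_k$ be the open set of all $z\in V$ such that
\[
|U[z]-U_*|<(2-2^{-k})\kappa,\quad |\alpha_j[z]-a_k^2|<\frac{a_k^2}4\ \ (1\le j\le n),\quad |\beta_j[z]|<a_k^3\ \ (j\in J).
\]
Obviously $\Ov z\in\mathcal V_0$. We fix $M\ge8$ so large that, for any $a\le1$, the bounds $|\alpha_j[z]|\le2a^2$ and $|\beta_j[z]|\le2a^3$ imply $|w[z]|\le Ma^2$. With $C$ and $a_*$ from Lemma \ref{L2}, we choose $\ep_0$ so that
\begin{equation}\label{I14}
\sqrt{\ep_0}\le a_*,\qquad nC\sqrt{\ep_0}\le\min\{1/16,\ \kappa/2\}.
\end{equation}
In particular,
\begin{equation}\label{I15}
\dist(z,K)\le Ma_k^2\quad\mbox{for any}\ z\in\mathcal V_k.
\end{equation}

For $\mathcal S\subset V$, let $\mathcal S^{(0)}=\mathcal S$, and let $\mathcal S^{(l+1)}$ be the union of all closed, possibly degenerate, segments $[z_-,z_+]$ with $z_\pm\in\mathcal S^{(l)}$ and $z_+-z_-\in\Lambda$. If $\mathcal S$ is open, so is each $\mathcal S^{(l)}$, because the segments can be translated. We claim that
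\begin{equation}\label{I16}
\mathcal V_k\subset\mathcal V_{k+1}^{(n)},\qquad k=0,1,\dots
\end{equation}

To see this, take $z\in\mathcal V_k$ and split it by Lemma \ref{L2} with $a=a_k$ and $i=1$. Split both end points with $i=2$, and continue up to $i=n$. For a point $z'$ split in the $i$-th step we choose
\[
\nu=\alpha_i[z']-a_{k+1}^2,\qquad \mu=\beta_i[z']/\nu\ \ \mbox{if}\ i\in J,\qquad \mu=0\ \ \mbox{otherwise}.
\]
The errors accumulated in at most $n$ steps do not exceed $nCa_k$ in $U$, $nCa_k^3$ in $\alpha_j$, and $nCa_k^4$ in $\beta_j$. By (\ref{I14}),
\begin{equation}\label{I17}
nCa_k<2^{-k-1}\kappa,\qquad nCa_k^3<\frac{a_{k+1}^2}4,\qquad nCa_k^4<a_{k+1}^3.
\end{equation}
It follows by induction on $i$ that each $z'$ satisfies $|U[z']-U_*|\le2\kappa$, $|\alpha_j[z']|\le2a_k^2$, $|\beta_j[z']|\le2a_k^3$, and $\alpha_i[z']\ge a_k^2/2$. Hence $a_k^2/4\le\nu\le2a_k^2$ and $|\mu|\le8a_k$, so the lemma is indeed applicable. Up to the errors, the $i$-th step sets $\alpha_i$ equal to $a_{k+1}^2$ and $\beta_i$ (if $i\in J$) equal to zero, and it leaves the other coordinates unchanged. By (\ref{I17}), all points produced in the last step belong to $\mathcal V_{k+1}$. This proves (\ref{I16}).

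The set
\[
\mathcal H=\bigcup_{k,l\ge0}\mathcal V_k^{(l)}
\]
is open and bounded. We define the set of \emph{subsolutions} as
\[
\mathcal X_0=\left\{z=\Ov z+\omega\ \Big|\ \omega\in C^\infty_c(\Omega;V)\ \mbox{solves (\ref{I5})},\ z(t,x)\in\mathcal H\ \mbox{for all}\ (t,x)\in\Omega\right\}.
\]
It contains the constant function $\Ov z$.

\subsubsection{Oscillatory lemma}

Let $\mathcal Q=(-1/2,1/2)^2$. A function $\omega\in C_c^\infty(\mathcal Q;V)$ that solves (\ref{I5}) and has zero mean will be called a \emph{perturbation}. Note that (\ref{I5}) is invariant under translations and dilations of $\R^2$.

\begin{Lemma}\label{L3}
For any $z\in\mathcal H$ and $\theta>0$, there is a perturbation $\omega$ such that
\[
z+\omega\in\mathcal H\ \mbox{in}\ \mathcal Q,\qquad \int_{\mathcal Q}\dist(z+\omega,K)\dx\dt<\theta.
\]
\end{Lemma}

\bProof
By (\ref{I16}), we have $z\in\mathcal V_k^{(l)}$ with $k$ as large as we wish and some $l$. In view of (\ref{I15}) and the boundedness of $\mathcal H$, it suffices to show the following by induction on $l$. For $z\in\mathcal V_k^{(l)}$, there is a perturbation $\omega$ such that $z+\omega\in\mathcal H$ everywhere and $z+\omega\in\mathcal V_k$ outside a set of arbitrarily small measure.

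For $l=0$ we take $\omega=0$. For $l\ge1$ we may assume that $z_\pm=z+\tau_\pm\zeta\in\mathcal V_k^{(l-1)}$, where $\tau_-<0<\tau_+$ and $\zeta\in\Lambda_s$. Let $h$ be a smooth $1$-periodic function of zero mean with values in $[\tau_-,\tau_+]$, equal to $\tau_-$ or $\tau_+$ on intervals filling almost the whole period. Let $h_b$ denote its $b$-th periodic primitive. Let $\phi\in C_c^\infty(\mathcal Q)$, $0\le\phi\le1$, be equal to $1$ on an open square $\mathcal Q'$ filling almost all of $\mathcal Q$.

For each block $\{l_0,\dots,l_0+b-1\}$, with $c$ the corresponding parameter of $\zeta$, we set
\[
\psi=cN^{-b}\phi(t,x)\,h_b\big(N(x-st)\big),
\]
\[
A_{l_0+j}=(-\partial_t)^j\partial_x^{b-j}\psi,\qquad B_{l_0+j}=(-\partial_t)^{j+1}\partial_x^{b-j-1}\psi,\qquad j=0,\dots,b-1.
\]
Then $\omega_N=[A,B]$ is a perturbation, and
\[
\omega_N=\phi\,h\big(N(x-st)\big)\zeta+O(1/N)\quad\mbox{uniformly in}\ \mathcal Q,
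\]
where the error vanishes in $\mathcal Q'$.

The segment $[z_-,z_+]$ is a compact subset of $\mathcal H$. Thus, for $N$ large, $z+\omega_N$ takes values in $\mathcal H$. In addition, it is identically equal to $z_-$ or $z_+$ on each of finitely many disjoint squares that fill $\mathcal Q$ up to a set of small measure. It remains to add, in each of these squares, a rescaled perturbation supplied by the induction hypothesis.
\eProof

\subsubsection{Baire's argument and infinitely many solutions}

Let ${\rm d}\mathfrak m=\exp(-|t|-|x|)\dx\dt$, and let $\mathcal X$ be the closure of $\mathcal X_0$ in the weak topology of $L^2(\Omega,\mathfrak m;V)$. Since $\mathcal H$ is bounded, $\mathcal X$ is a compact metrizable space, and its topology coincides with the weak-$*$ topology of $L^\infty$. We fix a compatible metric $d$.

We first check that for any $z\in\mathcal X_0$ and $\theta>0$ there is $z'\in\mathcal X_0$ with
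\begin{equation}\label{I18}
d(z,z')<\theta,\qquad \int_\Omega\dist(z',K)\dm<\theta.
\end{equation}
For $y\in\Omega$, let $\omega_y$ be given by Lemma \ref{L3} for the point $z(y)$ and some $\theta'>0$. The range of $z(y)+\omega_y$ is compact in $\mathcal H$ and $z$ is continuous. Hence, for all sufficiently small $\sigma>0$, the function $z+\omega_y((\cdot-y)/\sigma)$ takes values in $\mathcal H$ on the square $y+\sigma\mathcal Q\subset\Omega$, and the $\mathfrak m$-average of its distance from $K$ over this square is less than $2\theta'$.

By Vitali's theorem, finitely many disjoint squares of this kind, with sides less than a given $\sigma_0$, cover $\Omega$ up to a set of $\mathfrak m$-measure less than $\theta'$. Adding the corresponding perturbations to $z$, we get $z'\in\mathcal X_0$. The second inequality in (\ref{I18}) holds if $\theta'$ is small. The first one holds if $\sigma_0$ is small, since $|z'-z|\le{\rm diam}\,\mathcal H$ and $z'-z$ has zero mean over each square.

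The functional
\[
I[z]=\int_\Omega|z|^2\dm
\]
is lower semi-continuous on $\mathcal X$. By Baire's theorem, its points of continuity are dense in $\mathcal X$. Let $z$ be one of them. By (\ref{I18}), there are $z_k\in\mathcal X_0$ such that $z_k\to z$ in $\mathcal X$ and $\int_\Omega\dist(z_k,K)\dm\to0$. As $I[z_k]\to I[z]$, the convergence is strong in $L^2(\Omega,\mathfrak m;V)$. Therefore $z\in K$ a.e., which means $z=Z(U)$ with $U=U[z]\in\mathcal N$. Moreover, $1_\Omega(z-\Ov z)$ solves (\ref{I5}), being a weak-$*$ limit of solutions of this linear system.

Choosing a sequence of continuity points that converges to $\Ov z$, we complete the proof of Theorem \ref{TI}.

\section{Solutions emanating from shocks}
\label{s}

The oscillations obtained in Theorem \ref{TI} carry more entropy $\eta$ than their mean value, so they cannot appear spontaneously in a constant state. A shock, however, dissipates $\eta$ at a positive rate, and a part of this amount can be used to feed them. Accordingly, we consider the Riemann data
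\begin{equation}\label{s1}
U_0(x)=U_l\ \ \mbox{for}\ x<0,\qquad U_0(x)=U_r\ \ \mbox{for}\ x>0.
\end{equation}

\subsection{Radiation pressure}

We start by applying Theorem \ref{TI} to a gas. Put $\Gamma=(\gamma+1)/2$. On average, the oscillations add a certain amount to the internal energy, and $\Gamma$ times that amount to the pressure. This is the classical acoustic radiation pressure of Rayleigh \cite{Ray}.

\begin{Lemma}\label{L4}
For any $\gamma>1$ there is $\ep_1>0$ with the following property. Let $\Ov\vr>0$, $\Ov p>0$, $\Ov u\in\R$, $0<\ep<\ep_1$, and
\begin{equation}\label{s2}
\widetilde p=(1+\Gamma\ep)\,\Ov p,\qquad \widetilde e=\Big(\frac1{\gamma-1}+\ep\Big)\Ov p.
\end{equation}

Then, for any non-empty open $\Omega\subset\R^2$, equations (\ref{i1}--\ref{i3}) have bounded distributional solutions $[\vr,u,p,e]$ in $\R^2$ such that
\[
[\vr,u,p,e]=[\Ov\vr,\Ov u,\widetilde p,\widetilde e]\ \ \mbox{outside}\ \Omega,\qquad \vr\ge\frac{\Ov\vr}2,\quad \frac p{\vr^\gamma}=\frac{\Ov p}{\Ov\vr^\gamma},\quad e=\frac p{\gamma-1}\ \ \mbox{in}\ \Omega.
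\]
The restrictions of these solutions to any non-empty open subset of $\Omega$ form an infinite set.
\end{Lemma}

\bProof
Equations (\ref{i1}--\ref{i3}), with no relation imposed among $\vr$, $p$ and $e$, are invariant under Galilean transformations and under changes of the units of mass and time. We may therefore assume $\Ov\vr=1$, $\Ov u=0$, $\Ov p=1/\gamma$.

We apply Theorem \ref{TI} with $\delta=1/2$ to the isentropic system with $p=\vr^\gamma/\gamma$, at $\Ov U=U_*=(1,0)$. Here $U=(\vr,m)$, $m=\vr u$, $F=(m,\Pi)$, and the momentum flux, the energy and the energy flux read
\[
\Pi=\frac{m^2}\vr+\frac{\vr^\gamma}\gamma,\qquad E=\frac{m^2}{2\vr}+\frac{\vr^\gamma}{\gamma(\gamma-1)},\qquad Q=\frac{m^3}{2\vr^2}+\frac{m\vr^{\gamma-1}}{\gamma-1}.
\]
We label the two families by $\pm$, with $r_\pm=(1,u\pm\vr^{(\gamma-1)/2})$. At $U_*$,
\[
r_\pm=(1,\pm1),\qquad (Dr_\pm)r_\pm=(0,\pm\Gamma).
\]
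Writing $\vr=1+\sigma$, the terms of order two and three in the Taylor expansions at $U_*$ are
\begin{align*}
\Pi:&\quad m^2+\frac{\gamma-1}2\sigma^2-m^2\sigma+\frac{(\gamma-1)(\gamma-2)}6\sigma^3,\\
E:&\quad \frac12m^2+\frac12\sigma^2-\frac12m^2\sigma+\frac{\gamma-2}6\sigma^3,
\end{align*}
while the quadratic part of $Q$ is $m\sigma$. In the coordinates $(\Pi,E,Q)$, formulas (\ref{I2}) give
\begin{equation}\label{s3}
X_\pm=(\Gamma,1,\pm1),\qquad Y_\pm=\Big(\frac{\gamma^2-1}6,\ \frac{5\gamma-7}{12},\ *\Big),
\end{equation}
where the last entry is not needed.

If $\gamma\ne3$, we take $\eta=E$ and $L=\{1\}$. Then $W$ is three-dimensional with coordinates $(\Pi,E,Q)$. The vectors $X_-,X_+,Y_+$ form its basis, since
\[
\frac{\gamma^2-1}6-\Gamma\,\frac{5\gamma-7}{12}=\frac{(\gamma+1)(3-\gamma)}{24}\ne0.
\]
If $\gamma=3$, then $\Pi=2E$, and we take $\eta=2E$ and $L=\{1,2\}$. Now $W$ is two-dimensional and $X_-,X_+$ form its basis. Thus (\ref{I3}) holds for any $\gamma>1$.

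By (\ref{s3}), we have $X_-+X_+=2(\Gamma,1,0)$. Hence the vector
\[
\Ov z=Z(U_*)+\frac\ep{2\gamma}(X_-+X_+)
\]
consists precisely of the densities and fluxes in (\ref{i1}--\ref{i3}) evaluated at $[1,0,\widetilde p,\widetilde e]$. The assertion follows from Theorem \ref{TI} and Remark \ref{RI}, with $\ep_1=2\gamma\ep_0$.
\eProof

\subsection{Riemann and Lipschitz data for the Euler system}

We are now in a position to state the main result.

\begin{Theorem}\label{Ts1}
Let $\gamma>1$. Consider either the complete or the isentropic Euler system with the data (\ref{s1}), where $U_l$ and $U_r$ have positive density and pressure. Suppose that the standard self-similar solution contains at least one shock, which is the case, in particular, if $u_l>u_r$.

Then the problem admits infinitely many bounded entropy solutions in $(0,\infty)\times\R$. Their restrictions to $(0,T)\times\R$ form an infinite set for any $T>0$.
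\end{Theorem}

\bProof
We recall the structure of the standard solution, which is the same for both systems, see Smoller \cite[Chapters 17, 18]{Smo}. There are continuous, strictly increasing functions $\Phi_l,\Phi_r$ on $(0,\infty)$, with $\Phi_l(p_l)=\Phi_r(p_r)=0$, such that the following holds for any $P>0$:
\begin{itemize}
\item The state $U_l$ is joined by an admissible backward facing wave to a state with pressure $P$ and velocity $u_l-\Phi_l(P)$. This wave is a shock if and only if $P>p_l$. In that case, the density increases across the shock and the entropy inequality is strict.
\item A state with pressure $P$ and velocity $u_r+\Phi_r(P)$ is joined to $U_r$ by an admissible forward facing wave, all of whose speeds exceed $u_r+\Phi_r(P)$.
\end{itemize}
In the absence of shocks, the velocity in the standard solution is non-decreasing in $x$, so that $u_l\le u_r$. If a shock is present, the standard solution corresponds to the root $P_*$ of $u_l-\Phi_l(P)=u_r+\Phi_r(P)$. Reflecting $x$ and $u$ if necessary, we may assume $P_*>p_l$.

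\medskip
\noindent{\it Step 1: The modified shock.}
For $(P,\ep)$ close to $(P_*,0)$, put $\widetilde p=P$ and determine $\Ov p$ and $\widetilde e$ from (\ref{s2}). Define
\begin{equation}\label{s4}
\Ov\vr=\Ov p^{\,1/\gamma}\ \ \mbox{(isentropic case)},\qquad \Ov\vr=\vr_l\,\frac{2\widetilde e+P+p_l}{2e_l+P+p_l}\ \ \mbox{(complete case)}.
\end{equation}
For $\ep=0$ this is the density behind the usual shock, so $\Ov\vr>\vr_l$ by continuity. Let
\[
j=\left(\frac{P-p_l}{1/\vr_l-1/\Ov\vr}\right)^{1/2},\qquad s=u_l-\frac j{\vr_l},\qquad \Ov u=s+\frac j{\Ov\vr}.
\]
The states $[\vr_l,u_l,p_l,e_l]$ and $[\Ov\vr,\Ov u,P,\widetilde e]$ satisfy the Rankine-Hugoniot conditions for (\ref{i1}) and (\ref{i2}), with the speed $s$ and the mass flux $j>0$. Given these, the condition for (\ref{i3}) is equivalent to the Hugoniot relation
\[
\frac{\widetilde e}{\Ov\vr}-\frac{e_l}{\vr_l}=\frac{P+p_l}2\Big(\frac1{\vr_l}-\frac1{\Ov\vr}\Big),
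\]
which holds in the complete case by (\ref{s4}).

The function $\Ov u=\Ov u(P,\ep)$ is continuous, and $\Ov u(P,0)=u_l-\Phi_l(P)$. By the intermediate value theorem, for all small $\ep>0$ we can find $P=P(\ep)$ such that
\begin{equation}\label{s5}
\Ov u=u_r+\Phi_r(P),\qquad P(\ep)\to P_*\ \mbox{as}\ \ep\to0.
\end{equation}
We fix $\ep\in(0,\ep_1)$ so small that the strict entropy inequality valid at $(P_*,0)$ persists. In the isentropic case, this means that the jump with speed $s$ dissipates energy. In the complete case, it means that
\begin{equation}\label{s6}
\Ov S:=\log(\Ov p/\Ov\vr^\gamma)>S_l.
\end{equation}

\medskip
\noindent{\it Step 2: The fan.}
Consider the sector
\[
\Omega=\{(t,x)\ |\ t>0,\ st<x<\Ov ut\}.
\]
Define a self-similar field $[\vr,u,p,e]$ as follows. It equals the left state for $x<st$, and $[\Ov\vr,\Ov u,P,\widetilde e]$ in $\Omega$. For $x>\Ov ut$, it is the forward facing wave that joins the state with pressure $P$ and velocity $\Ov u$ to $U_r$, which exists by (\ref{s5}). In the complete case, we assign to this field the entropy $\Ov S$ in $\Omega$ and its usual entropy elsewhere.

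On both sides of the line $x=\Ov ut$, the velocity is $\Ov u$ and the pressure is $P$. Hence this line contributes nothing to the left-hand sides of (\ref{i1}--\ref{i4}). The line $x=st$ was treated in Step 1. In the complete case its contribution to (\ref{i4}) is $j(\chi(\Ov S)-\chi(S_l))$, which is non-negative for every non-decreasing $\chi$ by (\ref{s6}). The fan therefore satisfies all the required integral identities and inequalities with the data (\ref{s1}). It fails to be a solution only because the constitutive relations are violated in $\Omega$.

\medskip
\noindent{\it Step 3: Inserting the oscillations.}
We replace the fan in $\Omega$ by any of the fields provided by Lemma \ref{L4}. The constitutive relations are then satisfied a.e., and the density and the pressure are bounded and bounded away from zero.

By Lemma \ref{L4}, the changes of the densities and fluxes in (\ref{i1}--\ref{i3}), extended by zero outside $\Omega$, solve (\ref{I5}) in the whole plane. Consequently, the integrals in the weak formulation of (\ref{i1}--\ref{i3}) remain the same for every $\varphi\in C_c^\infty(\R^2)$. In the complete case, we have $S=\Ov S$ in $\Omega$ both before and after the replacement. The change of $[\vr\chi(S),\vr u\chi(S)]$ is thus $\chi(\Ov S)$ times the change of $[\vr,\vr u]$, and the weak formulation of (\ref{i4}) is not affected either.

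We have obtained bounded entropy solutions whose restrictions to $\Omega\cap\{t<T\}$ form an infinite set.
\eProof

\begin{Corollary}\label{Cs1}
Let $\gamma>1$. For both the complete and the isentropic Euler system, there exist Lipschitz initial data, arbitrarily close to a constant state in $W^{1,\infty}(\R)$, that give rise to infinitely many bounded entropy solutions in $(0,\infty)\times\R$.
\end{Corollary}

\bProof
Let $p=\vr^\gamma$ and $c=(\gamma\vr^{\gamma-1})^{1/2}$. Fix $T>0$ and numbers $\lambda_r<\lambda_l<R$. For $0\le t<T$, the relations
\[
u+\frac{2c}{\gamma-1}=R,\qquad u-c=\max\Big\{\lambda_r,\ \min\Big\{\lambda_l,\ \frac x{t-T}\Big\}\Big\}
\]
define a simple compression wave. It is a locally Lipschitz solution of (\ref{i1}--\ref{i3}) with constant entropy. As $t\to T$, it converges boundedly a.e. to Riemann data with
\[
u_l-u_r=\frac2{\gamma+1}(\lambda_l-\lambda_r)>0.
\]
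We continue it beyond $T$ by means of Theorem \ref{Ts1}. The initial data are close to a constant state if $\lambda_l-\lambda_r$ is small.
\eProof

\subsection{General systems and potential flow}

For weak shocks, the special structure of gas dynamics is not needed.

\begin{Theorem}\label{Ts2}
Let (\ref{I1}) and (\ref{I3}) hold, and let all characteristic fields be genuinely nonlinear at $U_*$. Suppose that $U_l$ and $U_r$ are sufficiently close to $U_*$ and that Lax's solution of the Riemann problem (\ref{i5}), (\ref{s1}) contains a shock.

Then this problem admits infinitely many bounded entropy solutions.
\end{Theorem}

\bProof
We use the following facts, see Lax \cite{Lax} and Smoller \cite[Chapters 17, 20]{Smo}. Near $U_*$, the solution consists of $n$ waves. The $j$-th of them is a shock or a rarefaction with speeds close to $\lambda_j(U_*)$. The state on either side of a $j$-wave is a $C^1$ function of the state on the other side and of the strength $\sigma_j$, and its derivative in $\sigma_j$ is close to $\pm r_j(U_*)$. Finally, a non-trivial shock satisfies the entropy inequality strictly.

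Suppose that the $k$-th wave is a shock with speed $s^0$ between the states $U_-^0$ and $U_+^0$, and assume first that $k<n$. Fix $s_*\in(\lambda_k(U_*),\lambda_{k+1}(U_*))$. Multiplying $r_n$ by a large constant, we may achieve
\begin{equation}\label{s7}
\sum_{j=1}^n(\lambda_j-s_*)D^2\eta[r_j,r_j]>0\quad\mbox{near}\ U_*.
\end{equation}
Let $U_-=U_-(\sigma_1,\dots,\sigma_{k-1})$ be the state reached from $U_l$ by waves of the first $k-1$ families. Let $U_+=U_+(\sigma_{k+1},\dots,\sigma_n)$ be the state joined to $U_r$ by waves of the last $n-k$ families. Between them, in the sector $\Omega=\{t>0,\ st<x<s_*t\}$, we place the vector $\Ov z$ from (\ref{I4}). The Rankine-Hugoniot conditions on $\partial\Omega$ read
\begin{align}
F(\Ov U)+\ep G(\Ov U)-F(U_-)&=s(\Ov U-U_-),\label{s8}\\
F(U_+)-F(\Ov U)-\ep G(\Ov U)&=s_*(U_+-\Ov U),\label{s9}
\end{align}
where $G=\frac12\sum_jD^2F[r_j,r_j]$.

These are $2n$ equations for the $2n$ unknowns $\Ov U$, $s$, and $\sigma_j$, $j\ne k$. For $\ep=0$ they are solved by Lax's solution, with $\Ov U=U_+^0$. Since $s_*$ is not an eigenvalue of $DF(U_+^0)$, the linearization of (\ref{s9}) at this point says that $\Ov U$ and $U_+$ have the same variation. The linearization of (\ref{s8}) then becomes
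\[
\big(DF(U_+^0)-s^0\big)\dot U_+-\big(DF(U_-^0)-s^0\big)\dot U_--\dot s\,(U_+^0-U_-^0)=0.
\]
The vector multiplying $\dot\sigma_j$ here is close to $\pm(\lambda_j-\lambda_k)r_j(U_*)$, and the direction of $U_+^0-U_-^0\ne0$ is close to that of $\pm r_k(U_*)$. The linearization is therefore invertible. By the implicit function theorem, (\ref{s8}), (\ref{s9}) have a solution depending on small $\ep$ in a $C^1$ way. In particular, $U_+-\Ov U=O(\ep)$.

The entropy inequality on the line $x=st$ holds for small $\ep$ by continuity. On the line $x=s_*t$, it requires the last component of $\mathcal R_{s_*}(Z(U_+)-\Ov z)$ to be non-positive. The other components vanish by (\ref{s9}), and $\ell_{\Ov U}\mathcal R_{s_*}DZ(\Ov U)=0$ by (\ref{I6}). Using (\ref{I7}), we see that the last component equals
\[
\ell_{\Ov U}\Big(\mathcal R_{s_*}\big(Z(U_+)-\Ov z\big)\Big)=-\frac\ep2\sum_{j=1}^n(\lambda_j-s_*)D^2\eta[r_j,r_j]+O(\ep^2),
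\]
which is negative for small $\ep>0$ by (\ref{s7}). It remains to replace $\Ov z$ in $\Omega$ by the functions $Z(U_m)$ from Theorem \ref{TI}. As before, this does not change the integrals in (\ref{i6}), (\ref{i7}).

If $k=n$, we use the mirror image of this construction. The sector is placed to the left of the shock, with $s_*\in(\lambda_{n-1}(U_*),\lambda_n(U_*))$, and $r_1$ is enlarged so that the sum in (\ref{s7}) is negative.
\eProof

As an application, consider compressible potential flow in $\R^d$,
\begin{equation}\label{s10}
\partial_t\vr+{\rm div}_x(\vr{\bf v})=0,\qquad \partial_t{\bf v}+\nabla_xb=0,\qquad {\rm curl}_x{\bf v}=0,\qquad b=\frac{|{\bf v}|^2}2+\frac{\vr^{\gamma-1}}{\gamma-1}.
\end{equation}
Its entropy solutions are those satisfying
\begin{equation}\label{s11}
\partial_tE+{\rm div}_x(\vr b\,{\bf v})\le0,\qquad E=\frac12\vr|{\bf v}|^2+\frac{\vr^\gamma}{\gamma(\gamma-1)}.
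\end{equation}
The energy $E$ is a strictly convex function of $(\vr,{\bf v})$ in the subsonic region. The next result disproves the uniqueness conjectured in \cite{Ell}.

\begin{Corollary}\label{Cs2}
Let $d\ge1$ and $\gamma>1$. There are Riemann data, arbitrarily close to the rest state $\vr=1$, ${\bf v}=0$, for which (\ref{s10}), (\ref{s11}) has infinitely many bounded, uniformly subsonic solutions.
\end{Corollary}

\bProof
Planar flows ${\bf v}=(v(t,x_1),0,\dots,0)$ are irrotational, so it is enough to take $d=1$. Let $U=(\vr,v)$, $U_*=(1,0)$, and $L=\emptyset$. Both fields are genuinely nonlinear, with $r_\pm=(1,\pm\vr^{(\gamma-3)/2})$. At $U_*$ we have $r_\pm=(1,\pm1)$ and $(Dr_\pm)r_\pm=(0,\pm(\gamma-3)/2)$.

As coordinates in $W$ we use $(\vr v,b,E,\widetilde q)$, where $\widetilde q=\vr vb-\vr v/(\gamma-1)$. With $\vr=1+\sigma$, the terms of order two and three of these four functions are, respectively,
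\[
\sigma v,\qquad \frac{v^2}2+\frac{\gamma-2}2\sigma^2+\frac{(\gamma-2)(\gamma-3)}6\sigma^3,
\]
\[
\frac{v^2+\sigma^2}2+\frac{\sigma v^2}2+\frac{\gamma-2}6\sigma^3,\qquad \sigma v+\frac{v^3}2+\frac\gamma2\sigma^2v.
\]
Hence
\[
X_\pm=\Big(\pm1,\ \frac{\gamma-1}2,\ 1,\ \pm1\Big),
\]
\[
Y_\pm=\Big(\pm\frac{\gamma-3}4,\ \frac{(\gamma-3)(2\gamma-1)}{12},\ \frac{5\gamma-7}{12},\ \pm\frac{3\gamma-1}4\Big).
\]
The $2\times2$ determinant formed by the first and last entries of $X_+,Y_+$ equals $(\gamma+1)/2$. The one formed by the two middle entries equals $(\gamma+1)^2/24$. Taking sums and differences of the $\pm$ vectors, we conclude that $X_\pm,Y_\pm$ form a basis of $W$.

Theorem \ref{Ts2} now applies to any sufficiently weak shock near $U_*$. Choosing $\delta$ in Theorem \ref{TI} small, we keep the solutions close to $U_*$, and hence subsonic.
\eProof

\section{Concluding remarks}
\label{c}

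Theorem \ref{TI} also answers the compactness question of \cite{DiP2,KMS} for the $p$-system with its energy,
\begin{equation}\label{c1}
\partial_tv-\partial_xu=0,\qquad \partial_tu+\partial_xp(v)=0,\qquad \partial_t\Big(\frac{u^2}2-\int^vp\Big)+\partial_x\big(p(v)u\big)=0.
\end{equation}

\begin{Corollary}\label{Cc}
Let $p$ be smooth, with $p'<0$ and $4p'p'''\ne5(p'')^2$ at $v_*$. Then there is a sequence of weak solutions of the three equations (\ref{c1}) in $\R^2$, with values in any prescribed neighborhood of $(v_*,u_*)$, that has no subsequence converging in $L^1_{\rm loc}$.
\end{Corollary}

\bProof
Take $U=(-v,u)$, $L=\{1\}$, and $c=\sqrt{-p'}$. In the variables $(v,u)$, the eigenvectors are $r_\pm=(1,\mp c)$. In the coordinates $(p,\eta,q-u_*p)$ of $W$ we find
\[
X_\pm=\Big(\frac{p''}2,\ -p',\ \pm c^3\Big),\qquad Y_\pm=\Big(\frac{p'''}6,\ -\frac{5p''}{12},\ *\Big).
\]
The determinant of the first two entries equals $(4p'p'''-5(p'')^2)/24$, so (\ref{I3}) holds. We apply Theorem \ref{TI} with $\Omega=\R^2$. Strong convergence of a subsequence would imply $\Ov z\in Z(\mathcal O)$, which is false.
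\eProof

Let us point out the limits of our results. For the isentropic system we have imposed only the physical energy inequality, and we do not claim the inequalities for the other convex entropies. Indeed, DiPerna \cite{DiP2} showed that a second entropy restores compactness of small oscillations in the genuinely nonlinear $p$-system. For the complete system, on the other hand, our solutions satisfy the whole family (\ref{i4}). We also make no claim that they can be obtained as vanishing viscosity limits.

There is no conflict with the uniqueness theorems quoted in Section \ref{i}, each of which requires either more regularity or $n=1$. Rather, Theorem \ref{Ts1} applied to a single weak shock shows that the strong trace hypothesis in \cite{CKV} cannot be removed.

Finally, the solutions from Theorem \ref{Ts1} may be viewed as planar flows in $\R^d$, and as such they have no vorticity. Thus excluding vorticity does not restore uniqueness of entropy solutions to the multidimensional Euler system.

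\end{document}
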